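\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\supp}{\operatorname{supp}}

\title[Lifespan of nearly planar Euler flows]{Sharp lifespan for nearly planar solutions of the incompressible three dimensional Euler equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a smooth planar flow in a box whose smooth three dimensional perturbations, of size $\eps$ in a H\"older norm, can blow up at time $\frac\pi2\log\log\frac1\eps+O(1)$ and no earlier. Thus the double logarithmic lower bound for the lifespan is sharp, including its constant.
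\end{abstract}

\maketitle

\section{Introduction}

An ideal fluid in the box $D=(-1,1)\times(0,1)\times(0,1)$ obeys the Euler equation
\begin{equation}\label{euler}
\p_t\om+(u\cdot\nabla)\om=(\om\cdot\nabla)u,\qquad \om=\curl u,\quad \operatorname{div}u=0,\quad u\cdot n|_{\p D}=0.
\end{equation}
A solution is \emph{planar} if $u=(u_1,u_2,0)$ does not depend on $x_3$. There is then no vortex stretching. We say that a solution \emph{blows up at time} $T$ if it is $C^\infty$ on $\overline D\times[0,T)$ and $\int_0^T\|\nabla u\|_\infty dt=\infty$. Given a smooth planar flow with initial vorticity $\om_0^\flat$, let $T_\alpha(\eps)$ be the infimum of the blow-up times of solutions with $\|\om_0-\om_0^\flat\|_{C^\alpha}\le\eps$.

The double exponential upper bound of the two dimensional theory leads to $T_\alpha(\eps)\gtrsim\log\log\frac1\eps$. Estimates of this kind were proved by Danchin \cite{D} for the Boussinesq system and for flows with small swirl, and by Danchin and Fanelli \cite{DF} for nearly homogeneous fluids. For recent progress see \cite{LXY} and the references there. As far as we know, no matching upper bound was available in any of these problems, so the double logarithm could have been an artifact of the method.

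Singular solutions of the Euler equation are now known to exist. Elgindi \cite{E} constructed them in $C^{1,\alpha}$, Elgindi and Jeong \cite{EJ} in domains with corners, and Chen and Hou \cite{CH}, with computer assistance, from smooth data in a cylinder. Blow-up from smooth data in $\mathbb R^3$ was obtained in \cite{O}; see also \cite{Zh,ABC}. To our knowledge, these works do not address the lifespan near a planar flow. On the two dimensional side, Kiselev and \v Sver\'ak \cite{KS} showed that double exponential growth occurs at a hyperbolic point on the boundary, and Zlato\v s \cite{Z2} found its maximal rate $2/\pi$.

In this paper we use the mechanism of \cite{KS} to determine the lifespan.

\begin{theorem}\label{main}
There exist $\alpha_0>0$ and a global smooth planar flow in $D$ with $\|\om_0^\flat\|_\infty=1$ such that, for every $0<\alpha\le\alpha_0$,
\[ T_\alpha(\eps)=\frac\pi2\log\log\frac1\eps+O(1)\qquad\text{as }\eps\to0. \]
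The vorticity of the singular solutions that we construct stays bounded in every $L^p$, $p<\infty$.
\end{theorem}

If the planar flow has $\|\om_0^\flat\|_\infty=1$ and $\|\om_0^\flat\|_{C^1}\le\Gamma$, the general lower bound is $\frac\pi2\log(\log\frac1\eps/\log\Gamma)-C$; see Proposition~\ref{lower}. Measuring the perturbation in a stronger norm does not improve it.

\begin{theorem}\label{second}
For every $m\ge1$ and all sufficiently large $T$ there are arbitrarily large $\Gamma$ with the following property. There exist a smooth planar flow on $[0,T]$ with $\|\om_0^\flat\|_\infty=1$, $\|\om_0^\flat\|_{C^1}\le\Gamma$, and a solution that blows up no later than $T$, such that
\[ \|\om_0-\om_0^\flat\|_{C^m}\le\Gamma^{-\frac1{20}e^{2T/\pi}}. \]
\end{theorem}

The construction works as follows. A Kiselev--\v Sver\'ak flow on the wall $x_2=0$ compresses $x_1$ and stretches $x_2$. It therefore amplifies a weak layer of vorticity that points along $e_2$ and lies close to the plane $x_1=0$. We attach this layer to the other wall $x_3=0$. Once it is strong, it forms a Kiselev--\v Sver\'ak flow of its own, which compresses $x_1$ and stretches $x_3$. That flow amplifies a third layer attached to $x_2=0$, and so on. Each layer is nearly planar, so it does not stretch its own vorticity. The decisive point is the self-amplification found in \cite{KS}: a layer that initially occupies $R$ logarithmic scales produces a stretching $e^{KR}$ with $K$ as large as we wish. The initial amplitudes can then decay faster than any power of the length scales, and the data are $C^\infty$.

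Several ideas come from other works. Amplification of inner vortices by outer ones is the scheme of C\'ordoba, Mart\'\i nez-Zoroa and Zheng \cite{CMZ}, where the data have a small H\"older exponent. Passing to the limit along exact solutions with summable increments of the data is also the strategy of \cite{O}, whose layers are oscillatory. Spreading the vorticity over many scales, so that the main term of \cite{KS} dominates, is an idea used in \cite{E}. The barrier in Lemma~\ref{planar} and the constant $2/\pi$ are from \cite{Z2}.

\section{Preliminaries}

We write $\|\cdot\|_p$ for the $L^p$ norm. Higher norms are taken in $D$. Let $s(t)$ be the supremum of the operator norm of the symmetric part of $\nabla u(\cdot,t)$. After reflection across the faces of $D$, the velocity is periodic and $u=\curl\Psi$, where $-\Delta\Psi=\om$ and $\operatorname{div}\Psi=0$. The last identity shows that
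\begin{equation}\label{two}
\text{$\p_ju$ and $\nabla u_j$ are singular integrals of the components $\om_i$ with $i\ne j$.}
\end{equation}

We begin with the lower bound. It needs no symmetry.

\begin{proposition}\label{lower}
Let $0<\alpha<1$, $\Gamma\ge e$ and $\eps\ge0$. Let $u$ be a smooth solution on $[0,T)$ with $\|\om_0\|_{C^\alpha}\le\Gamma$, $\|\om_{0,3}\|_\infty\le1+\eps$ and $\|(\om_{0,1},\om_{0,2})\|_2\le\eps$. There is $C_\alpha$ such that, if $C_\alpha e^{2T/\pi}\log\Gamma\le\log\frac1\eps$, then
\[ \int_0^T\|\nabla u\|_\infty dt\le C_\alpha e^{2T/\pi}\log\Gamma . \]
\end{proposition}

\begin{proof}
Constants here depend on $\alpha$. The component $\Psi_j$ satisfies the Dirichlet condition on the faces parallel to $e_j$ and the Neumann condition on the other two. Since $u$ is tangent to the faces, $\om_j$ vanishes on the edges parallel to $e_j$. Angular cutoffs therefore split $\om_j$ into $C^\alpha$ pieces, each vanishing near all Dirichlet faces but one. Reflection and the Schauder estimate for a flat boundary give $\|\nabla^2\Psi_j\|_{C^\alpha}\le C\|\om_j\|_{C^\alpha}$.

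Put $\Lambda(t)=\log\Gamma+\int_0^t\|\nabla u\|_\infty$. The standard H\"older estimate gives $\|\nabla u\|_{C^\alpha}\le e^{C\Lambda}$. By \eqref{euler} and \eqref{two}, $\|(\om_1,\om_2)\|_2\le\eps e^{C\Lambda}$. By interpolation, $\om_1,\om_2,\p_3u,\nabla u_3$ and $\om\cdot\nabla u_3$ have $C^{\alpha/2}$ norms at most $\eps^\theta e^{C\Lambda}$ for some $\theta>0$.

As long as $e^{C\Lambda}\le\eps^{-\theta/2}$, the equation for $\om_3$ gives
\[ \|\om_3\|_\infty\le1+\eps^{\theta/4},\qquad \|\om_3\|_{C^{\alpha/2}}\le C\Gamma e^{\frac\alpha2\int_0^ts}. \]
Hence $\nabla u$ oscillates by $O(1)$ over the distance $\ell=\frac1{10}\Gamma^{-2/\alpha}e^{-\int_0^ts}$. On a slice $x_3=\text{const}$, replace $\nabla(u_1,u_2)$ by its average over a nearby disk of radius $\ell$. The planar kernel for the strain has modulus $|\sin2\varphi|/(2\pi|z|^2)$, and the planar divergence is at most $\eps^{\theta/2}$. So
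\[ \frac d{dt}\log\frac1\ell=s\le\Big(\frac2\pi+C\eps^{\theta/4}\Big)\log\frac1\ell+C . \]
Thus $\Lambda\le Ce^{2t/\pi}\log\Gamma$, and the hypothesis on $T$ closes the argument.
\end{proof}

From now on, velocities are defined on $(\mathbb R/2\mathbb Z)^3$, with $u_j$ odd in $x_j$ and even in the other two variables. A vorticity is \emph{admissible} if it is a sum of two divergence free fields with disjoint supports, one smooth on the closed slab $0\le x_2\le1$ and the other on $0\le x_3\le1$. By elliptic regularity in a slab, the velocity is then smooth on $\overline D$.

The velocity of each part is harmonic near the support of the other. There it equals its mollification $M_d$ by a radial kernel of small radius $d$. So the usual iteration in $H^m$ of the two slabs gives a local admissible solution. It continues as long as $\int\|\nabla u\|_\infty dt$ is finite, and
\begin{equation}\label{Hm}
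\|\nabla u\|_{H^m}\le C_m\|\om\|_{H^m}\le C_m\|\om_0\|_{H^m}\exp\Big(C_m\int_0^t\|\nabla u\|_\infty\Big).
\end{equation}
The singular integrals that occur have norm $O(p)$ on $L^p$, $p\ge2$. Interpolating between $L^p$ and $C^1$ gives the following bound, in two or three dimensions. If $g$ is such a transform of $f$ and $\|f\|_\infty\le A$, then
\begin{equation}\label{log}
\|g\|_\infty\le CA\log(2+\|g\|_{C^1}/A).
\end{equation}

We also need a planar flow that grows at the maximal rate.

\begin{lemma}\label{planar}
There is a global admissible planar flow with $\|\om\|_\infty=1$, whose initial vorticity vanishes near $x_1=0$, such that $\p_2u_2(0,t)\ge ce^{2t/\pi}$ for some $c>0$.
\end{lemma}

\begin{proof}
Let $g=-\om_3$, with $0\le g\le1$ on $(0,1)^2$, and put
\[ J(\rho)=\frac4\pi\int_{(0,1)^2\cap\{|y|>\rho\}}\frac{y_1y_2}{|y|^4}\,g\,dy . \]
We use the lemma of \cite{KS} in the form of \cite[Lemma 2.1]{Z1} and \cite[Lemma 2.1]{Z2}: for $x\in(0,\frac12]^2$,
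\[ u_j=(-1)^jx_j(J(|x|)+B_j),\qquad |B_1|\le C+C\log_+\tfrac{x_2}{x_1},\quad |B_2|\le C+C\log_+\tfrac{x_1}{x_2}. \]
Define $b$ and $N$ by $b'=-(J(b)+C_1)b$, $b(0)=\frac14$, and $N'=\frac2\pi N-C_2\sqrt N$. For $N(0)$ large, $N\ge\frac12N(0)e^{2t/\pi}$. With $\sigma=\log(b/x_1)$, let
\[ \mathcal O_t=\{0<\sigma<N,\ 0<x_2<x_1e^{\sqrt\sigma}\}. \]
Choose smooth data with $g=1$ on $\mathcal O_0$ and $g=0$ near $x_1=0$ and $x_1=1$. The solution is global by Proposition~\ref{lower} with $\eps=0$.

While $g=1$ on $\mathcal O_t$, we have $J(|x|)-J(b)=\frac2\pi\sigma+O(1+\sqrt\sigma)$ on the upper side of $\mathcal O_t$. The material derivative of $\log(x_2/x_1)-\sqrt\sigma$ there is at least
\[ \frac4\pi\sigma-C(1+\sqrt\sigma)+\frac{C_1-C}{2\sqrt\sigma}, \]
which is positive for large $C_1$. On the right side $u_1/x_1>b'/b$. On the left side $u_1/x_1<b'/b-N'$ if $C_2$ is large. So no particle enters $\mathcal O_t$, and $g=1$ there for all $t$. Finally, $\p_2u_2(0,t)\ge J(0)-C\ge cN$.
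\end{proof}

\section{The Key Lemma}

We need a finer version of the lemma of \cite{KS}, for vorticity that varies slowly in logarithmic coordinates. Fix a smooth odd function $\phi$, concave on $(0,\infty)$, with $\phi(z)=z$ on $[0,\frac12]$ and $\phi=1$ on $[2,\infty)$. In this section $z\in\mathbb R^2$ and $Y_j=\phi(z_j)\p_j$.

Let $\xi$ be odd in both variables, smooth on the closed first quadrant, zero near the origin and supported in $|z|\le\rho_0$. Put $\psi=(-\Delta)^{-1}\xi$ and, in polar coordinates,
\[ \bar\xi(\rho)=\int_0^{\pi/2}\xi(\rho,\varphi)\sin2\varphi\,d\varphi,\qquad J(\rho)=\frac2\pi\int_\rho^\infty\bar\xi(\sigma)\frac{d\sigma}\sigma . \]
Then $\p_1\p_2\psi(0)=J(0)$.

\begin{lemma}\label{key}
Suppose that $|\xi|\le2$, $|Y\xi|\le\lambda$, $|Y^2\xi|\le P$, and that $|\xi|\le d$ for $|z_1|\ge d$, where $d\log(3+\rho_0)\le\lambda\le1$. Then in the first quadrant
\begin{gather}
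|\p_1\p_2\psi-J(|z|)|\le C(|\bar\xi(|z|)|+\lambda),\qquad|\p_1^2\psi|+|\p_2^2\psi|\le C,\label{k1}\\
|Y\nabla^2\psi|\le C+C\lambda\log(2+P/\lambda),\label{k2}\\
z_1\p_1\Big(\frac{\p_2\psi}{z_1}\Big)=-\frac2\pi\bar\xi(z_1)+O(\lambda)\qquad\text{for }z_2=0,\ 0<z_1\le\tfrac12 .\label{k3}
\end{gather}
If also $\xi\ge0$ in the part of this quadrant where $|z|\le1$, then
\begin{equation}\label{k4}
\p_1\p_2\psi(z)\le J(0)+C\lambda .
\end{equation}
\end{lemma}

\begin{proof}
Note that $|\rho\bar\xi'|\le C\lambda$ for $\rho\le1$, and $|\bar\xi|\le Cd$ for $\rho\ge\frac12$.

Let $|z|\le\frac12$. Rescale so that $|z|=1$, and let $\xi'=\xi-\bar\xi(1)$ in the quadrant. The mean of $|\xi'|$ over $2^j\le|z'|\le2^{j+1}$ is at most $C\lambda(1+|j|)$ for every integer $j$. As $z'\to\infty$, the Green's function of the quadrant is $\frac4\pi z_1z_2z_1'z_2'|z'|^{-4}+O(|z'|^{-4})$, and this expansion can be differentiated in $z$. Subtracting the leading term for $|z'|>1$ gives
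\[ \psi=J(1)z_1z_2+\bar\xi(1)\psi_*+\psi',\qquad \psi_*=-\frac1\pi\operatorname{Im}(w^2\log w)-\frac{z_2^2}2+c_*z_1z_2 . \]
Here $w=z_1+iz_2$, $c_*$ is an absolute constant, and $\psi'$ is the contribution of $\xi'$. Near $z$, the function $\psi'$ is the Newtonian potential of the odd extension of $\xi'$, cut off to the disk of radius $\frac18$ about $z$, plus a function whose $C^3$ norm is $O(\lambda)$.

Let $z_\tau$ be the larger coordinate of $z$ and $z_\nu$ the other one. In that disk $|\p_\tau\xi'|\le C\lambda$ and $|\p_\tau^2\xi'|\le C(P+\lambda)$. Putting one derivative on $\xi'$ gives $|\p_\tau\nabla\psi'|\le C\lambda$ near $z$, and so $|\nabla\psi'|\le C\lambda$ as well. Splitting the singular integral at radius $\lambda/(P+\lambda)$, and integrating by parts in $z_\tau$ inside, gives
\[ |\p_\tau^2\nabla\psi'|\le C\lambda\log(2+P/\lambda). \]
The identity $\p_\nu^2\psi'=-\xi'-\p_\tau^2\psi'$ bounds $\p_\nu^2\psi'$, $\p_\tau\p_\nu^2\psi'$ and $z_\nu\p_\nu^3\psi'$. Since $z_1\p_1(\p_2\psi_*/z_1)=-2/\pi$ on $z_2=0$, we obtain \eqref{k1}--\eqref{k3}.

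For $|z|\ge\frac12$ we apply the same local argument to $\xi$ itself, without rescaling. The exterior of the disk contributes $O(d\log(3+\rho_0))$, and $J(|z|)=O(\lambda)$.

Finally, positivity and the bound on $\rho\bar\xi'$ give $J(0)-J(\rho)\ge c\,\bar\xi(\rho)^2/\lambda$ for $\rho\le1$. Together with \eqref{k1}, this gives \eqref{k4}.
\end{proof}

\section{Adding a Layer}

Fix a small absolute constant $\eta$, then a large absolute constant $L$, and then a large integer $k_0$. Let $T\ge1$, $k\ge k_0$ and $r=e^{-R}$. For an admissible solution on $[0,T]$, put
\[ \Omega(t)=\p_2u_2(0,t),\qquad X=\int_0^T\Omega\,dt . \]
A \emph{pseudo-orbit} is a Lipschitz curve $\gamma$ with $|\gamma(0)|\le r^{1/3}$ and $|\gamma'-u(\gamma,t)|\le r^{1/3}$. We call $u$ a $(k,R)$-\emph{amplifier} if the following hold, with all time integrals taken over $[0,T]$.

\begin{itemize}
\item[(H1)] $\om_0=0$ for $|x_1|\le r^\eta$, and $\|\om_0\|_{H^{10}}\le r^{-1}$.
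\item[(H2)] $\int(1+\|\om\|_\infty)\le\sqrt R$ and $\|\nabla u\|_\infty\le e^{\sqrt R}$.
\item[(H3)] $\int s\le\min(kR,X+\eta R)$.
\item[(H4)] $\int\|\p_3u_3\|_\infty\le\eta R$.
\item[(H5)] In $D$ we have $|\p_3\om|+|\p_3\nabla u|\le r^{-\eta}$ and $|\p_j\om|\le b(t)/|x_j|+r^{-\eta}$ for $j=1,2$, where $\int b\le\sqrt R$.
\item[(H6)] Every pseudo-orbit stays in $|x|\le\frac18$, and along it
\[ \int(\p_2u_2-\Omega)_+\le k^{-2},\qquad\int\big[(\p_2u_2)_-+(\p_3u_3)_-\big]\le\sqrt R . \]
\end{itemize}
Let $T^-$ be the first time $t\ge0$ with $\int_t^Ts\le R/10$.

\begin{proposition}\label{step}
Let $u$ be a $(k,R)$-amplifier with $R\ge R_0(k)$. Let $\tilde k\in\{k,k+1\}$ and $\tilde R=LkR$. There is $\zeta_0$ with
\begin{equation}\label{size}
\|\zeta_0\|_{C^m}\le C_me^{2\sqrt R-X+6mR}\qquad\text{for all real }m\ge0,
\end{equation}
such that the solution $\tilde u$ with initial vorticity $\om_0+\zeta_0$ exists on $[0,T]$. After $x_2$ and $x_3$ are exchanged, $\tilde u$ is a $(\tilde k,\tilde R)$-amplifier with $\tilde X\ge\tilde k\tilde R/3$ and $\tilde T^-\ge T^-$. Moreover,
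\begin{equation}\label{close}
\|\nabla(\tilde u-u)\|_\infty\le r^{1/20}\ \text{ for }t<T^-,\qquad\|\tilde\om-\om\|_p\le Ce^{2\sqrt R}r^{1/(2p)}\ \text{ for }t\le T .
\end{equation}
\end{proposition}

\begin{proof}
We write $C$ for absolute constants and $G$ for constants that depend only on $k$. The symbols $o(\cdot)$ refer to $R\to\infty$ with $k$ fixed. We write $A\prec B$ if $|A|\le r^{-C\eta}B$ for large $R$. This absorbs factors $e^{o(R)}$. We choose $\eta$ so that each of the finitely many exponents $C\eta$ below is less than $1/100$.

\emph{The data.} Let $\delta=\eta/(8k)$. Take $0\le F\le1$ supported in $[5,6]$, equal to $1$ on $[5+\delta,6-\delta]$, with $|F^{(j)}|\le C_j\delta^{-j}$. Let $f$ be odd, with $f(x_1)=F(R^{-1}\log\frac1{x_1})$ for $x_1>0$. Let $0\le\chi\le1$ be an even bump supported in $[-1,1]$ with $\chi(0)=1$. Let $\vartheta$ be smooth, with $\vartheta(z)=z$ for $z\le\frac14$, $\vartheta(z)=0$ for $z\ge1$, and $|\vartheta'|\le1$. Set
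\[ \zeta_0=a_0\curl\big(f(x_1)\,\chi(x_2/r)\,r^2\vartheta(|x_3|/r^2)\,e_1\big). \]
Then $\om_0+\zeta_0$ is admissible, by (H1). Put $a(t)=a_0\exp\int_0^t\Omega$ and $I(t)=\int_0^ta$. We choose $a_0$ so that
\begin{equation}\label{choice}
R\big(e^{2I(T)/\pi}-1\big)=\Lambda:=\tilde k\tilde R/2 .
\end{equation}
Thus $I(T)\le C\log(Lk)$. Since $|\Omega|\le e^{\sqrt R}$, we have $e^{-CkR}\le a\le e^{2\sqrt R}$. As $a_0=a(T)e^{-X}$, this gives \eqref{size}. Note that $a$, $T$ and $\|\nabla u\|_\infty$ are all $\prec1$. By (H3),
\begin{equation}\label{rate}
\exp\int_{t'}^ts\ \le\ r^{-\eta}\,a(t)/a(t')\qquad\text{for }t'\le t .
\end{equation}

\emph{Notation.} Write $\tilde\om=\om^*+\zeta$, where $\om^*$ and $\zeta$ are the transports of $\om_0$ and $\zeta_0$ by $\tilde u$. Let $V$ and $U$ be their velocities. Put
\[ \ell=r\exp\Big(-\int_0^ts\Big),\quad h=r^2\ell,\quad y=x/h,\quad\bar V=M_\ell V,\quad W=\bar V+U, \]
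and $D_t=\p_t+W\cdot\nabla$. While the two supports are $2\ell$ apart, $W=\tilde u$ near $\supp\zeta$. We compare $\zeta$ with $\Theta e_2$, where
\[ D_t\Theta=(\p_2\bar V_2)\Theta,\qquad\Theta(0)=\zeta_{0,2}. \]
Along a trajectory of $W$, let $\mu=a_0\exp\int_0^t\p_2\bar V_2$. Then $|\Theta|\le\mu$.

Let $\phi_2=h$, let $\phi_j=h\phi(y_j)$ for $j=1,3$, and let $Y_j=\phi_j\p_j$. To make $Y_1$ and $Y_3$ periodic, we cut them off where $|x_j|>\frac13$. Pointwise estimates involving $Y$ are made in $\Pi=\{|x_1|,|x_3|\le\frac14\}$. There $[D_t,Y_i]=-\sum_jc_{ij}Y_j$, with
\[ c_{ij}=\frac{Y_iW_j}{\phi_j}\quad(i\ne j),\qquad c_{ii}=(1-\kappa_i)(\p_iW_i+s)+\kappa_i\,x_i\p_i\Big(\frac{W_i}{x_i}\Big). \]
Here $\kappa_2=0$, and $\kappa_i=y_i\phi'(y_i)/\phi(y_i)\in[0,1]$ for $i=1,3$. We split $c=c^V+c^U$, and include $s$ in $c^V$.

We assume the following on $[0,t_1]$ and improve each bound. The constant $G_1$ is fixed in Step 5.
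\begin{itemize}
\item[(B1)] $\|\nabla(V-u)\|_\infty\le r^{1/2}$ and $\operatorname{dist}(\supp\om^*,\supp\zeta)\ge2\ell$.
\item[(B2)] $|\Theta|\le2a$ and $|\zeta-\Theta e_2|\le r^{1/4}a$. Also $|\zeta|+|\Theta|\le r^{1/2}a$ for $|y_1|\ge r$.
\item[(B3)] $|Y\Theta|\le G_1a/R$.
\item[(B4)] $|c^U|+|Y\zeta|\le\sqrt R\,a$.
\item[(B5)] $\Theta\ge0$ for $y_1>0$, $0<y_3\le2$.
\end{itemize}
Initially $r^3\le|y_1|\le r^2$ on $\supp\zeta$, and all assumptions except (B4) are immediate. Assumption (B4) is used only under time integrals, so Step 5 also proves it at $t=0$.

\medskip\emph{Step 1. Rough bounds.} By (H2), (H3) and (B1), $\int\|\nabla V\|_\infty\le2kR$. By \eqref{Hm} and \eqref{log}, $\|\nabla U\|_\infty\le Ca(GR+\int_0^t\|\nabla U\|_\infty)$. Gronwall's inequality gives
\begin{equation}\label{rough}
\|\nabla U\|_\infty\le GRa,\qquad\|(\zeta,\Theta,\nabla U)\|_{H^{10}}\le e^{GR}a .
\end{equation}
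The support of $\zeta$ has volume at most $Cr^8$, so $\|U\|_\infty\le Car^{8/3}$. Hence trajectories in $\supp\zeta$ are pseudo-orbits of $u$. By (H6), they stay in $|x|\le\frac18$, and along them
\begin{equation}\label{mu}
\mu(t)/\mu(t')\le e^{k^{-2}+o(1)}a(t)/a(t')\qquad\text{for }t'\le t .
\end{equation}
This improves $|\Theta|\le2a$. By (H4), $x_3\prec r^2$ on $\supp\zeta$. Since $\curl V=0$ there, (H5) and (B1) give
\begin{equation}\label{V23}
\p_3V_2=\p_2V_3\prec r^{1/2}\qquad\text{on }\supp\zeta .
\end{equation}

The $y$-derivatives of $\nabla\bar V$ are $O(r^2\|\nabla V\|_\infty)$. For $i\ne j$, the entry $\p_i\bar V_j$ vanishes on both $x_i=0$ and $x_j=0$. So if $i\in\{1,3\}$ and $|y_i|\le2$, the off-diagonal entries in row $i$ and column $i$ of $c^V$ are $\prec r^2$, and $c^V_{ii}\ge-Cr^{1/2}$. If $|y_i|\le\frac12$, then $c^V_{ii}\prec r^2$. On $\supp\zeta$, the block formed by the remaining indices is conjugate, by a diagonal matrix of signs, to a block of the symmetric matrix $\nabla V+s\,\mathrm{Id}$. Therefore
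\begin{equation}\label{cV}
c^V\ge-Cr^{1/2}\text{ as a quadratic form on }\supp\zeta,\qquad|Y^jc^V|\le C_j(1+\|\nabla V\|_\infty).
\end{equation}

\medskip\emph{Step 2. Conormal estimates.} On each slice $x_2=\text{const}$, let $\psi$ be the periodic solution of $-(\p_1^2+\p_3^2)\psi=\Theta$. Below, $\nabla^2\psi$ is its Hessian in $(x_1,x_3)$. Put $\|g\|_{j,q}=\sum_{i\le j}\|Y^ig\|_q$.

The fields $Y_i$ are tangent to the planes across which $\zeta$ jumps, and $[\p_i,Y_i]$ is a bounded multiple of $\p_i$. Commuting them with the div-curl system gives, for $1<q<\infty$ and uniformly in $h$,
\begin{equation}\label{ell}
\|\nabla U\|_{j,q}\le C_{j,q}\|\zeta\|_{j,q},\qquad\|\nabla^2\psi\|_{j,q}\le C_{j,q}\|\Theta\|_{j,q}.
\end{equation}
The quotient $U_j/x_j$ is the average of $\p_jU_j$ over a segment. So, by Hardy's inequality, $c^U$ cut off to $\Pi$ satisfies $\|c^U\|_{j-1,2}\le C_j\|\zeta\|_{j,2}$. The $Y_i$ have bounded divergence, so the Gagliardo--Nirenberg and Moser inequalities hold for them uniformly in $h$.

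Apply $Y^j$ to the equations for $\zeta$ and $\Theta$, and let $E=\sum_{j\le M}R^{-j}\|Y^j(\zeta,\Theta)\|_2$. We estimate the terms as follows.
\begin{itemize}
\item The stretching terms with no derivative on $\nabla W$ contribute $\|\nabla W\|_\infty E$.
\item The top order terms containing $c^V$ have a good sign, by \eqref{cV}.
\item The other terms containing $\bar V$ are of lower order, and gain a factor $R^{-1}$.
\item By Moser's inequality, the terms containing $c^U$ contribute at most $C_M(\|c^U\|_\infty+\|Y(\zeta,\Theta)\|_\infty)E$.
\item For $l\ge1$, \eqref{ell} with $q=2j/l$ gives $\|Y^{j-l}\zeta\,Y^l\nabla U\|_2\le C_j\|\zeta\|_\infty\|\zeta\|_{j,2}$.
\end{itemize}
Hence
\[ E'\le\Big(\|\nabla W\|_\infty+C_M\big(\sqrt R\,a+R^{-1}(1+\|\nabla V\|_\infty)\big)\Big)E . \]
So for every $M$ and all large $R$, we have $\|(\zeta,\Theta)\|_{M,2}\le e^{GR}a$, with $G$ \emph{independent of} $M$.

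Let $g$ be a fixed linear combination of components of $\zeta,\Theta,\nabla U$ and $\nabla^2\psi$. Then
\begin{equation}\label{interp}
|Yg|+|Y^2g|\le e^{o(R)}(\|g\|_\infty+ra).
\end{equation}
Indeed, by \eqref{rough} it suffices to consider points with $|x_1|,|x_3|\ge e^{-G'R}$, for a large $G'$. The box about such a point with sides $|\phi_i|/4$ has volume at least $e^{-GR}$. Interpolation in this box between $L^\infty$ and the $M$-th order bound costs a factor $e^{GR/M}$, and $M$ is arbitrary.

\medskip\emph{Step 3. The velocity of the layer.} On each slice, the field $(U_1+\p_3\psi,\,U_3-\p_1\psi)$ has curl $\zeta_2-\Theta$ and divergence $-\p_2U_2$. By (B2), \eqref{two}, \eqref{log} and \eqref{interp}, the quantities
\begin{equation}\label{err}
\zeta-\Theta e_2,\quad\p_2U,\quad\nabla U_2,\quad\p_i(U_1+\p_3\psi),\quad\p_i(U_3-\p_1\psi)\qquad(i=1,3)
\end{equation}
and their first $Y$-derivatives are $\prec r^{1/4}a$.

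Apply Lemma~\ref{key} on each slice to $\xi=\Theta/a$, in the variables $(y_1,y_3)$, with $\lambda=G_1/R$, $d=r^{1/2}$ and $P=e^{o(R)}$. Then $\lambda\log(2+P/\lambda)=o(1)$. Periodicity adds to $\psi$ a function that is smooth in $\Pi$ and of size $\prec r^2a$. Let $\mathcal J=aJ$. In $\Pi$ we obtain
\begin{equation}\label{U}
\begin{gathered}
\p_3U_3,\ \frac{U_3}{x_3},\ -\p_1U_1,\ -\frac{U_1}{x_1}\ =\ \mathcal J(|y|)+O(a),\\
-Ca\le\mathcal J(\rho)\le Ca\Big(1+\log_+\frac r\rho\Big),
\end{gathered}
\end{equation}
and all other entries of $\nabla U$ are $O(a)$. The bounds on $\mathcal J$ come from (B5) and (B2). Outside $\Pi$, $|\nabla U|\le C\|\zeta\|_1$ is negligible.

Since $\bar V_j/x_j+s\ge-r^{1/2}$, two facts about trajectories follow. First, $|y_3|\ge e^{-G}|y_3(0)|$. The set where $\Theta<0$ in the quadrant starts in $y_3\ge1/(4r)$, so this improves (B5). Second, once $|y_1|$ reaches a level $\rho\ge r$, it stays above $e^{-G}\rho$.

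\medskip\emph{Step 4. The layer stays thin.} A trajectory in $\supp\zeta$ is said to be in the \emph{core} until $|y_1|$ first equals $r$. In the core, incompressibility and \eqref{U} give
\[ \frac d{dt}\log(|y_1|\mu)\le s+\|\p_3u_3\|_\infty+Ca+Cr^{1/2}. \]
By (H4) and \eqref{rate},
\begin{equation}\label{flux}
|y_1|\mu\prec r^2a .
\end{equation}

Next we show that $\zeta\prec\mu$ in the core. Let $\beta=r^{1/2}$. For $j=1,3$, put $\nu_j=\min(|y_j|/\beta,1)$ and $\tau_j=\zeta_j/(\nu_j\mu)$. With $\{i,j\}=\{1,3\}$,
\begin{equation}\label{tilt}
D_t\tau_j=\Big(\p_jW_j-\frac{D_t\nu_j}{\nu_j}-\p_2\bar V_2\Big)\tau_j+\frac{\nu_i\p_iW_j}{\nu_j}\tau_i+\frac{\p_2W_j}{\nu_j}\,\frac{\zeta_2}\mu .
\end{equation}
If $|y_j|<\beta$, the first coefficient equals $c_{jj}-s-\p_2\bar V_2\le c_{jj}+r^{1/2}$. The other two are bounded by $C|c_{ij}|$ and $\beta|c_{2j}|$.

Otherwise $j=3$. The first coefficient is then at most $\|\p_3u_3\|_\infty+(\p_2u_2)_-+Ca+Cr^{1/2}$, the second is $O(a+r)$, and the third is $\p_2W_3$.

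By (B4), (H4) and (H6), the propagator of the homogeneous system is $\prec1$. Also $\tau_j(0)=O(r)$. Therefore
\begin{equation}\label{tau}
\tau_j\prec r^{1/2}+\big(r^{1/2}+\sup|\p_2W_3|\big)\sup|\zeta_2/\mu|,
\end{equation}
with suprema over the past of the trajectory. On the other hand, \eqref{V23} and \eqref{err} give
\[ D_t(\zeta_2/\mu)\prec r^{1/4}\big(|\zeta_2/\mu|+|\tau_1|+|\tau_3|\big). \]
Since $\p_2W_3\prec1$, the two estimates show that $|\zeta_2|\le2\mu$ and $\tau_j\prec1$.

When the trajectory leaves the core, $\mu$ and $\zeta$ are thus $\prec ra$ by \eqref{flux}. From then on $|y_1|\ge e^{-G}r$, so $|\nabla U|\le Ga$ along it. Both $\mu$ and $|\zeta|$ then grow at rate at most $s+Ga+r^{1/2}$. By \eqref{rate},
\begin{equation}\label{tail}
\mu+|\zeta|\prec ra\qquad\text{after the core phase.}
\end{equation}
This improves the last part of (B2). For $h\le d\le\ell$ we now have $M_d\zeta\prec ra$. The kernel that maps $\zeta$ to $U-M_dU$ is bounded by $C|x|^{-2}$ and supported in $|x|\le d$. Using \eqref{log} as well, we get
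\begin{equation}\label{moll}
\|\nabla M_dU\|_\infty+d^{-1}\|U-M_dU\|_\infty\prec ra .
\end{equation}

\medskip\emph{Step 5. Slow variation.} Along trajectories in $\supp\zeta$,
\begin{equation}\label{YT}
D_t(Y\Theta/\mu)=-c\,(Y\Theta/\mu)+(\Theta/\mu)\,Y\p_2\bar V_2,
\end{equation}
and the last term is $\prec r^2$. By \eqref{cV} and (B4), $Y\Theta\prec\mu$. After the core phase this is $\prec ra$.

Let $q=\|Y_2\Theta\|_\infty/a$, so that $q(0)=O(r^2)$. By \eqref{log} and \eqref{err},
\[ \|Y_2\nabla U\|_\infty\le GRaq+r^{1/4-C\eta}a . \]
In the core, $c_{21}$ and $c_{23}$ obey the same bound up to $r^{1/2-C\eta}$, by Step 1. Also $c_{22}\ge-r^{1/5}$. In \eqref{YT}, the entries $c_{21}$ and $c_{23}$ multiply derivatives of $\Theta$ that have size $G_1a/R$. With \eqref{mu}, this gives $q(t)\le r^{1/4-C\eta}+G\int_0^taq$. Hence $q\prec r^{1/4}$ and $Y_2\nabla U\prec r^{1/4}a$.

Together with \eqref{k2}, \eqref{err} and \eqref{U}, this yields
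\[ |Y\nabla U|+|c^U|\le C_0a,\qquad C_0\text{ absolute.} \]
Returning to \eqref{YT}, we get $|Y\Theta|\le Ce^{CC_0I(T)}a/(\delta R)$. We take $G_1$ to be twice the coefficient of $a/R$ here. This improves (B3) and, by \eqref{err}, also (B4).

\medskip\emph{Step 6. The vorticity keeps its direction.} Compare $\p_2U$ with its difference quotient of step $r^{1/2}h$. By \eqref{moll} with $d=h$ and the bound $|Y_2\nabla U|\le C_0a$, we get $\p_2U\prec r^{1/2}a$. Now \eqref{V23}, \eqref{tau} and \eqref{tail} give $\zeta_1,\zeta_3\prec r^{1/2}a$ everywhere. By \eqref{two} and \eqref{log}, $\nabla U_2\prec r^{1/2}a$. Since
\[ D_t(\zeta_2-\Theta)=\p_2V_2\,(\zeta_2-\Theta)+\zeta_1\p_1V_2+\zeta_3\p_3V_2+\zeta\cdot\nabla U_2, \]
we get $\zeta_2-\Theta\prec r^{1/2}a$. So (B2) is improved.

\medskip\emph{Step 7. The old flow is hardly disturbed.} Let $w=M_\ell U$. Near $\supp\om^*$ we have $\tilde u=V+w$. The $H^3$ estimate for $\om^*$, with \eqref{moll}, gives
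\begin{equation}\label{old}
\|\om^*\|_{H^3}+\|\nabla V\|_{C^1}\le e^{CkR},
\end{equation}
where $C$ does not depend on $L$. The same bound holds for $u$.

Let $v=V-u$ and $\varpi=\curl v$. The field $V$ solves the Euler equation with force $w\times\om^*$. So $\frac d{dt}\|v\|_2\le s\|v\|_2+\|U\|_2\|\om^*\|_\infty$, and $\|v\|_2\prec r^2a$ by \eqref{rate}. Moreover,
\[ \big(\p_t+(V+w)\cdot\nabla\big)\varpi=\varpi\cdot\nabla(V+w)+\om\cdot\nabla(v+w)-(v+w)\cdot\nabla\om . \]
Fix $p>2$. To bound the last term we use (H5), Hardy's inequality for $(v_j+w_j)/x_j$, and
\[ \|v\|_p\le r^\eta\|\varpi\|_p+C_pr^{-2\eta}\|v\|_2 . \]
With \eqref{moll}, this gives
\[ \frac d{dt}\|\varpi\|_p\le s\|\varpi\|_p+C_p(1+\|\om\|_\infty+b)\big(\|\varpi\|_p+r^{1-C\eta}a\big). \]
The coefficient of $s$ is exactly one, so \eqref{rate}, (H2) and (H5) yield $\|\varpi\|_p\prec ra$. Interpolating with \eqref{old}, for a large $p=p(k)$, gives $\|\nabla v\|_\infty\le r^{3/4}$.

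By \eqref{moll}, $|U(x)-U(x')|\prec r|x-x'|$ when $|x-x'|\ge\ell$. So the distance between the supports decreases at a relative rate at most $s+r^{1/3}$. It starts above $r^\eta/2$, and therefore stays above $4\ell$. This improves (B1).

All the assumptions are now improved. By \eqref{rough}, $\tilde u$ exists on $[0,T]$.

\medskip\emph{Step 8. The double exponential growth.} We first compare $\bar\xi$ with the value of $\xi$ on the wall. Consider trajectories that end at $|y_1|\le e^Gr$. By Step 3, they satisfy $|y_1|\le e^{2G}r$ at all earlier times. Along them, $x_1\p_3\Theta/\mu$ grows at the rate
\[ W_1/x_1-\p_3W_3\le(\p_2u_2)_-+2(\p_3u_3)_-+Ca+Cr^{1/2}, \]
and its source terms are bounded by $C(a+r)$. By (H6), $|x_1\p_3\Theta|\le e^{G\sqrt R}a$. Use this bound for $y_3\le y_1e^{-G\sqrt R}/R$, and (B3) for larger $y_3$. The result is
\begin{equation}\label{wall}
a\bar\xi(\rho)=\Theta\big|_{y_1=\rho,\,y_3=0+}+o(a)\qquad\text{for }\rho\le e^Gr .
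\end{equation}

On the wall $x_3=0$, $x_1>0$, let $A$ be the initial first coordinate of a trajectory of $W$. Consider again trajectories that end at $y_1\le r$. By \eqref{k3} and \eqref{wall}, $c_{11}=\frac2\pi\Theta+o(a)+O(r)$ along them. The entries $c_{12}$ and $c_{21}$ are $\prec r^{1/4}$, and $c_{22}\ge-r^{1/5}$. The vector $(Y_1\log A,Y_2\log A)$ starts at $(1,0)$ and solves the linear system with matrix $-(c_{ij})_{i,j\le2}$. Hence
\begin{equation}\label{expand}
\frac{\p\log y_1}{\p\log A}=\exp\Big(\frac2\pi\int_0^t\Theta\,dt'+o(1)\Big).
\end{equation}
This is the mechanism of \cite{KS}: the strain from larger scales has cancelled, and the range of scales that the layer occupies grows exponentially.

By \eqref{rough}, $\Theta=0$ for $|y_1|\le e^{-GR}$. So \eqref{wall} and (B2) give, on each slice,
\[ \mathcal J(0)=\frac2\pi\int_0^r\Theta\big|_{y_3=0+}\frac{dy_1}{y_1}+o(R)\,a . \]
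Change variables to $\log A$, which ranges over an interval of length $R$ on the support. With $\theta=e^{k^{-2}}$, \eqref{mu} and \eqref{expand} show that on every slice
\[ \mathcal J(0)\le(1+o(1))\,\tfrac2\pi\theta\,aR\,e^{2\theta I/\pi}. \]
On the $x_1$-axis, $\mu=(1+o(1))a$, and the support stays in the core by \eqref{flux}. So on the slice $x_2=0$,
\[ \mathcal J(0)\ge(1-2\delta-o(1))\,\tfrac2\pi\,aR\,e^{2I/\pi}. \]
For large $k_0$, the product $k^{-2}I(T)$ is much smaller than $\delta$. Integrating in time and using \eqref{choice}, we obtain
\begin{equation}\label{growth}
\int_0^T\sup_{x_2}\mathcal J(0)\,dt\le(1+\delta)\Lambda,\qquad\int_0^T\mathcal J(0)\big|_{x_2=0}\,dt\ge(1-3\delta)\Lambda .
\end{equation}

\medskip\emph{Step 9. The new solution is an amplifier.} The roles of $x_2$ and $x_3$ are now exchanged. Put $\tilde r=e^{-\tilde R}$. We take $L$ so large that every factor $e^{CkR}$ is much smaller than $\tilde r^{-\eta}$.

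Conditions (H1), (H2) and (H4) follow from the form of $\zeta_0$, (B1), (B2), \eqref{rough} and \eqref{err}. Condition (H5) holds with $b=Ca$. This follows from \eqref{old}, the bounds on $Y\zeta$ and $Y_2\nabla U$ in Step 5, and $h^{-1}\le e^{CkR}$.

By \eqref{U}, \eqref{k4} and \eqref{growth},
\[ \int\tilde s\le(1+\delta)\Lambda+kR+G,\qquad\tilde X\ge(1-3\delta)\Lambda-R . \]
Since $4\delta\Lambda\le\eta\tilde R/2$, this gives (H3) and $\tilde X\ge\tilde k\tilde R/3$.

For $t<T^-$, \eqref{rate} gives $a\prec r^{1/10}$. With \eqref{rough} and (B1), this proves the first part of \eqref{close}. It also gives $\int_0^{T^-}\tilde s\le kR+1$, and so $\tilde T^-\ge T^-$. The second part of \eqref{close} follows from (B1), (B2) and the volume of $\supp\zeta$.

It remains to check (H6). Let $\gamma$ be a pseudo-orbit of $\tilde u$. Up to time $T^-$ we have $|\gamma|\le\tilde r^{1/3}e^{CkR}\le rh$. In the ball $|x|\le h$, \eqref{moll} gives $U\prec rh$. After $T^-$, therefore, $|\gamma|/h$ grows at rate at most $2s+1$, with a source $\prec r$. So $|\gamma|/h\prec r^{4/5}$ on $[0,T]$.

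The origin is within distance $h$ of $\supp\zeta$. Hence $\nabla V(\gamma)=\nabla u(0)+O(r^{1/2})$. Also $|\gamma_2|\le\tilde r^{1/3}e^{CkR}$, so replacing $\gamma_2$ by $0$ changes $\nabla U(\gamma)$ by $O(r)$. Then \eqref{k4} and \eqref{err} give
\[ \p_3\tilde u_3(\gamma)\le\p_3\tilde u_3(0)+Ga/R+r^{1/5}. \]
The time integral of the error is $o(1)$. Finally, apply (H6) for $u$ to the constant curve $0$, and use \eqref{U} and \eqref{err}. The negative parts of $\p_2\tilde u_2$ and $\p_3\tilde u_3$ along $\gamma$ then have total integral at most $\sqrt R+G\le\sqrt{\tilde R}$.
\end{proof}

\section{The Proof of the Main Theorems}

Start from a $(k,R)$-amplifier with $R\ge R_0(k)$, and apply Proposition~\ref{step} repeatedly. Increase $k$ by one whenever the new value of $R$ is at least $R_0(k+1)$. This gives solutions $u^n$ on $[0,T]$, with $k_n\to\infty$, $R_{n+1}=Lk_nR_n$, and $X_n\ge k_nR_n/3$ for $n\ge1$.

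By \eqref{size}, the initial vorticities converge in $C^\infty(\overline D)$. The times $T_n^-$ increase to a limit $T_*\le T$. By \eqref{close}, $\nabla u^n$ converges uniformly on $[0,t]$ for each $t<T_*$. By \eqref{Hm}, the limit $u^\infty$ is a smooth solution on $\overline D\times[0,T_*)$. Moreover,
\[ \int_0^{T_n^-}\|\nabla u^\infty\|_\infty dt\ge X_n-R_n/10-1\longrightarrow\infty . \]
So $u^\infty$ blows up at time $T_*\le T$. The second part of \eqref{close} is summable in $n$, so the vorticity stays bounded in each $L^p$, $p<\infty$. It remains to choose the first amplifier.

\begin{proof}[Proof of Theorem~\ref{main}]
Take the flow of Lemma~\ref{planar}. The lower bound for $T_\alpha(\eps)$ is Proposition~\ref{lower}.

For the upper bound, let $T$ be large and $R=C_3e^{2T/\pi}$. If $C_3$ is large, Proposition~\ref{lower} and \eqref{Hm} show that on $[0,T]$
\[ \int_0^T\|\nabla u\|_\infty\le\eta R,\qquad\|\nabla u\|_{C^1}+\|\nabla\om\|_\infty\le r^{-\eta}. \]
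Pseudo-orbits stay within $r^{1/4}$ of the origin, and $\Omega>0$. Hence $u$ is a $(k_0,R)$-amplifier, with $b=0$. By Lemma~\ref{planar}, $X\ge c_1R$ with $c_1>0$ independent of $T$.

Let $\alpha_0=\min(c_1/24,1/2)$. By \eqref{size}, the first layer has $C^\alpha$ norm at most $e^{-c_1R/2}$ for $\alpha\le\alpha_0$. The later layers have $C^1$ norms at most $e^{-R_n}$. So there is a perturbation of size at most $\exp(-ce^{2T/\pi})$ that blows up no later than $T$. This gives $T_\alpha(\eps)\le\frac\pi2\log\log\frac1\eps+C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{second}]
Fix $k\ge\max(k_0,120m+40)$, and let $T$ satisfy $e^{2T/\pi}\ge kL$. Run the proof of Proposition~\ref{step} with $u=0$, $\chi\equiv1$ and $a\equiv1$. The layer is now exactly planar and $V=0$. So $\zeta=\Theta e_2$, and Steps 6 and 7 are not needed. The support stays in $|x_1|,|x_3|\le\frac18$ because $\|U\|_\infty\le Cr^3$.

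In place of \eqref{choice} we have $\Lambda=R(e^{2T/\pi}-1)$. We set $\tilde k=k$ and $\tilde R=2\Lambda/k\ge LR$. Allow $G$ to depend on $T$. The factors $e^{CkR}$ in Step 9 become $e^{CR}$, and the remaining steps are unchanged.

For all large $R$ we obtain, after exchanging $x_2$ and $x_3$, a planar $(k,\tilde R)$-amplifier with $\tilde X\ge2\Lambda/3$. It has $\|\om_0^\flat\|_\infty=1$ and $\|\om_0^\flat\|_{C^1}\le\Gamma:=e^{6R}$. Start the iteration from this flow. By \eqref{size} and the choice of $k$, the added layers have total $C^m$ norm at most $e^{-\Lambda/2}\le\Gamma^{-\frac1{20}e^{2T/\pi}}$.
\end{proof}

\section{Discussion}

The growth found in \cite{KS} plays two roles above. In the planar background, it sets the time $\frac\pi2\log\log\frac1\eps$ at which the perturbation becomes large. In each later layer, it supplies the amplification that allows the data to be smooth.

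Two restrictions remain. In Theorem~\ref{main} the background is fixed and the perturbations are $C^\infty$, but their size is measured in $C^\alpha$ with $\alpha$ small. In Theorem~\ref{second} any $C^m$ norm is allowed, but the background depends on $T$. We have not proved the asymptotics for a fixed background and large $m$. By Proposition~\ref{step}, it would suffice to find one planar flow with $X\ge ce^{2T/\pi}$ that is a $(k,R)$-amplifier with $X\gg mR$ for all large $T$. The construction also needs two walls that meet along an edge, and it does not cover smooth domains. We do not know whether the double logarithmic bounds of \cite{D,DF,LXY} are sharp.

\begin{thebibliography}{99}

\bibitem{ABC} L.~Alp\"oge, T.~Buckmaster and M.~P.~Coiculescu, \emph{Finite-time singularity formation for the three-dimensional Euler equations}, arXiv:2611.26772.

\bibitem{CH} J.~Chen and T.~Y.~Hou, \emph{Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data I, II}, arXiv:2210.07191 and arXiv:2305.05660.

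\bibitem{CMZ} D.~C\'ordoba, L.~Mart\'\i nez-Zoroa and F.~Zheng, \emph{Finite time singularities to the 3D incompressible Euler equations for solutions in $C^\infty(\mathbb R^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$}, Ann. PDE \textbf{11} (2025), article 19.

\bibitem{D} R.~Danchin, \emph{Remarks on the lifespan of the solutions to some models of incompressible fluid mechanics}, arXiv:1201.6326.

\bibitem{DF} R.~Danchin and F.~Fanelli, \emph{The well-posedness issue for the density-dependent Euler equations in endpoint Besov spaces}, arXiv:1305.1129.

\bibitem{E} T.~M.~Elgindi, \emph{Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\mathbb R^3$}, Ann. of Math. \textbf{194} (2021), 647--727.

\bibitem{EJ} T.~M.~Elgindi and I.-J.~Jeong, \emph{Finite-time singularity formation for strong solutions to the axi-symmetric 3D Euler equations}, Ann. PDE \textbf{5} (2019).

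\bibitem{KS} A.~Kiselev and V.~\v Sver\'ak, \emph{Small scale creation for solutions of the incompressible two-dimensional Euler equation}, Ann. of Math. \textbf{180} (2014), 1205--1220.

\bibitem{LXY} Z.~Li, X.~Xiao and L.~Yang, \emph{A double-logarithmic lifespan bound for axisymmetric Euler equations with a small initial swirl}, arXiv:2610.25888.

\bibitem{O} OpenAI, \emph{Finite time blowup for the Euler equation}, preprint, 2026.

\bibitem{Zh} F.~Zheng, \emph{Finite-time blowup of the Euler equation without forcing}, arXiv:2610.02509.

\bibitem{Z1} A.~Zlato\v s, \emph{Exponential growth of the vorticity gradient for the Euler equation on the torus}, Adv. Math. \textbf{268} (2015), 396--403.

\bibitem{Z2} A.~Zlato\v s, \emph{Maximal double-exponential growth for the Euler equation on the half-plane}, arXiv:2507.04198.

\end{thebibliography}
\end{document}
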